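# Periodic Orbits and Degrees of Freedom of Linearly Stable Shear Flows in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Plane Couette flow, and Kolmogorov flow on a thin torus, are linearly stable at every Reynolds number. We show that in three dimensions, at every sufficiently large Reynolds number, the Navier–Stokes equations nevertheless have time-periodic solutions that are not steady in any moving frame. The unstable manifolds of these orbits have dimension at least proportional to the Reynolds number, and so does the attractor. This holds for Couette flow between no-slip walls in any periodic box, and for Kolmogorov flow in any direction on any flat torus. The solutions consist of a streamwise roll and streak sustained by three long oblique waves. The proof reduces their interaction to four explicit scalar equations and uses no computer assistance.

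## 1. Introduction

Three-dimensional shear flows become unsteady at large Reynolds number even when linear theory finds them stable. In this paper we study the Navier–Stokes equations with viscosity $\nu=1/\mathrm{Re}$ near the flows

$$U(y)\,\mathbf e_x,\qquad U(y)=y\quad\text{or}\quad U(y)=\sin y. \tag{1.1}$$

The first is plane Couette flow, which is linearly stable for all $\nu$ [19]. The second is Kolmogorov flow, which has the same property on a thin torus [17, 21]. Kolmogorov expected turbulent regimes at small viscosity even in the stable case [2], and expected the dimension of attractors to grow without bound [1]. In two dimensions this fails in the stable case, since the laminar flow attracts every solution [13, 16].

Dullin and Worthington [8] located the difference between two and three dimensions in the inviscid linearisation. It splits into classes, and these reduce to two-dimensional problems, except for the nilpotent *exceptional classes*, whose wavevectors are perpendicular to the velocity. They asked what part these classes play in transition.

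We show that the exceptional classes sustain unsteady motion for all time. For both flows (1.1) and every small $\nu$, there are at least $\mathrm{Re}^{3/2}/C$ periodic orbits, none of them a steady state or a travelling wave (Theorem 7.1). Each has at least $\mathrm{Re}/C$ unstable Floquet multipliers, so the attractor has dimension at least $\mathrm{Re}/C$ (Theorem 7.2).

Equilibria and periodic orbits of these flows have been computed numerically [18, 14, 21]. The cycle of rolls, streaks and waves behind them is the self-sustaining process of Waleffe [22], described by matched asymptotics in the vortex–wave interaction theory of Hall and Smith [11]. We use the scalings of that theory. The closest earlier works are its formal and numerical extension to several waves [20], and the observation that localised states can be shrunk to the viscous scale [7, 9]. We also use the sensitivity of unbounded Couette flow to long waves [15], and Fourier weights adapted to the Orr mechanism, in the spirit of [4]. Periodic orbits for Taylor–Green forcing have been established with computer assistance [5]. Classical lower bounds on attractor dimension count unstable modes of the laminar flow [3], and give nothing when it is stable. We know of no earlier proof of either theorem.

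As an example, take the flow $\sin x\,(0,\varphi,1)^{\mathsf T}$ of [8] on a torus whose second and third sides are shorter than $2\pi$. Its two-dimensional analogue has a one-point attractor for every $\nu$. In three dimensions it is still linearly stable. Yet for every $\varphi$, rational or not, its attractor at large $\mathrm{Re}$ contains periodic orbits and manifolds of dimension at least $\mathrm{Re}/C$.

## 2. The Navier–Stokes Equations and Shear Flows

We first fix the two settings. Both are governed near $y=0$ by unbounded Couette flow, for which we introduce coordinates adapted to a streak and a decomposition into classes.

### 2.1 Shear Flows

The velocity $\mathbf q$ satisfies

$$\mathbf q_t+\mathbf q\cdot\nabla\mathbf q+\nabla p=\nu\Delta\mathbf q-\nu U''(y)\mathbf e_x,\qquad \operatorname{div}\mathbf q=0, \tag{2.1}$$

in one of the following domains.

* **(T)** A flat torus on which $U(y)$ is well defined. Here $U$ is any smooth odd periodic function with $U'(0)=1$. After rotation and scaling this includes every flow in [8].
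* **(C)** The channel $|y|\le1$ with given periods in $x$ and $z$. Here $U=y$, and $\mathbf q=\pm\mathbf e_x$ at $y=\pm1$.

Until Section 7 we take $U=y$ and $y\in\mathbb R$. The solutions constructed are *odd*: $\mathbf q(t,-\mathbf x)=-\mathbf q(t,\mathbf x)$.

There are three parameters, chosen in this order: a large wave speed $c$, a small wavenumber $\eta$, and a small critical layer thickness $\delta$. We put $\nu=\eta\delta^3$. Constants in $\lesssim$ may depend on $c$, and those in $\lesssim_\eta$ and $O_\eta$ also on $\eta$. A quantity is $o(1)$ if it tends to zero when first $\delta\to0$ and then $\eta\to0$.

### 2.2 Streak Coordinates

For $\chi(y,z)$ with small gradient, let

$$\Theta(x,y,z)=(x,y+\chi,z),\qquad j=1+\chi_y,\qquad P=D\Theta/j,\qquad g=jD\Theta^{-1}D\Theta^{-\mathsf T}.$$

The nonzero entries of $g$ are $g_{xx}=g_{zz}=j$, $g_{yy}=(1+\chi_z^2)/j$ and $g_{yz}=g_{zy}=-\chi_z$. If $\mathbf q\circ\Theta=P\mathbf a$, then $\mathbf q$ is divergence free exactly when $\mathbf a$ is. The operators $\mathbf q\cdot\nabla$ and $\Delta$ become $j^{-1}\mathbf a\cdot\nabla$ and $j^{-1}\operatorname{div}g\nabla$. Define

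$$\mathcal L\mathbf a=D\Theta^{-1}\operatorname{div}\big(g\nabla(P\mathbf a)\big),\qquad \mathcal B(\mathbf a,\mathbf a')=D\Theta^{-1}\,\mathbf a\cdot\nabla(P\mathbf a').$$

Let $\langle\cdot\rangle$ be the average over $x$ and $t$. We look for

$$\mathbf q\circ\Theta=(y+\nu\delta^{-1/2}S)\,\mathbf e_x+\nu P(\mathbf V+\delta^{1/2}\mathbf u),\qquad \mathbf V=(0,V,jW), \tag{2.2}$$

with pressure $\nu^2\Pi+\nu\delta^{1/2}p$. The streak $\chi$, the roll $(V,W,\Pi)$ and the correction $S$ depend on $(y,z)$ only, and $V$ has zero $z$-average. The wave $\mathbf u=(u,v,w)$ has $\langle\mathbf u\rangle=0$. The fluctuating part of (2.1) is

$$\mathbf u_t+y\mathbf u_x+v\mathbf e_x+g\nabla p-\nu\mathcal L\mathbf u=-\nu\mathcal N,\qquad\operatorname{div}\mathbf u=0, \tag{2.3}$$

$$\mathcal N=\mathcal B(\mathbf V,\mathbf u)+\mathcal B(\mathbf u,\mathbf V)+\delta^{-1/2}\big(S\mathbf u_x+(\mathbf u\cdot\nabla S)\mathbf e_x\big)+\delta^{1/2}\big(\mathcal B(\mathbf u,\mathbf u)-\langle\mathcal B(\mathbf u,\mathbf u)\rangle\big).$$

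The averaged part holds if

$$\Delta(V,W)-\nabla\Pi=\operatorname{div}\Sigma,\qquad V_y+W_z=-(\chi_yW)_z,\qquad \Delta\chi+V=\partial_y(|\nabla\chi|^2/j), \tag{2.4}$$

$$\operatorname{div}\big(g\nabla S-S\mathbf V-\delta^{3/2}\langle u\mathbf u\rangle/j\big)=0. \tag{2.5}$$

Here, using $(y,z)$-components and taking divergences by rows,

$$\Sigma=PR+P\mathbf V\otimes\mathbf V+\Pi(P^{-\mathsf T}-I)+\nabla(V,W)-(\nabla P\mathbf V)g,\qquad R=\delta\langle\mathbf u\otimes\mathbf u\rangle .$$

The last equation of (2.4) is $\operatorname{div}(g\nabla y)=V$. It says that the new coordinate $y$ is a passive scalar stirred by the roll.

A subscript $0$ denotes the $z$-average. We integrate the $z$-averaged equations with zero constants:

$$W_0'=\Sigma_{zy,0},\qquad \Pi_0=-\Sigma_{yy,0},\qquad \chi_0'=(|\nabla\chi|^2/j)_0,$$

and likewise for (2.5). Then the mean flux of horizontal momentum equals that of Couette flow.

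### 2.3 Class Decomposition

All fields are superpositions of the modes

$$e^{i(ax+bz+\xi y-l\eta ct)},\qquad a=n\eta,\quad b=\sqrt{2/3}\,a+m,\qquad n,l,m\in\mathbb Z,\ \xi\in\mathbb R .$$

The left side of (2.3) preserves each *class* $(n,l)$. By reality it suffices to consider $n\ge0$. The exceptional classes are those with $n=0$.

For $n>0$ put $y_0=lc/n$ and $d=\delta n^{-1/3}$. Dividing (2.3) by $a$ and rescaling $p$ gives

$$T\mathbf u+a^{-1}v\mathbf e_x+\nabla p=\mathbf F_\chi+\mathbf F,\qquad T=i(y-y_0)-d^3\Delta, \tag{2.6}$$

where $\mathbf F_\chi=(I-g)\nabla p+d^3(\mathcal L-\Delta)\mathbf u$ and $\mathbf F=-d^3\mathcal N_{n,l}$. In these coordinates every critical layer $y=y_0$ is flat.

## 3. The Wave Classes

In this section we solve (2.6) for a given force $\mathbf F$, uniformly in $\delta$, and compute the response of a long wave to a weak streak. For later use we allow any real $n\ge\frac12$, and any $y_0$ whose imaginary part is nonnegative and bounded.

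### 3.1 The Couette Operator

Put $k^2=a^2+b^2$, $\kappa^2=k^2+\xi^2$, $K=1+k$, and

$$\lambda=K+|\xi|,\qquad\rho=K+\xi_+,\qquad\sigma=(K+\xi_-)^{-1},$$

where $\xi_\pm=\max(\pm\xi,0)$. Both $\rho$ and $\sigma$ are nondecreasing in $\xi$, and $\lambda\sigma=\rho/K$.

For $\phi=\sum_m\int\hat\phi_m(\xi)e^{i(ax+bz+\xi y)}d\xi$, let $|\phi|=\sum_m\|\hat\phi_m\|_{L^1}$ and $\|\phi\|=\sum_m\|\hat\phi_m\|_{L^2}$. Symbols inside these norms act as Fourier multipliers, and $|\phi|_\alpha=|\lambda^\alpha\phi|$. Define

$$[\mathbf F]=|a\rho F_1/K|+|\lambda F_2|+|\rho F_3|,\qquad[\mathbf F]_*=[\mathbf F]+|aF_1/\kappa|,$$

$$|||\mathbf u|||=[(d+d^3\lambda^2)\mathbf u]+d\,[(y-y_0)\mathbf u]+|\lambda\nabla p|+|v|+\sum_m\sup_\xi\big(\lambda|\hat v_m|+K|\hat w_m|\big).$$

**Lemma 3.1.** *For $\chi=0$, equation (2.6) has a unique divergence-free solution. With $B=\hat v_0(0)$,*
$$|||\mathbf u|||\lesssim[\mathbf F]_*+|B|\lesssim(1+a^{-2})[\mathbf F].$$

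*Proof.* The system is equivalent to

$$T\Delta v=f:=-k^2F_2-i\partial_y(aF_1+bF_3),\qquad\Delta p=\operatorname{div}\mathbf F-2iv,\qquad Tw=F_3-p_z, \tag{3.1}$$

together with $au=iv_y-bw$. The only tempered solution of $T\phi=f$ is

$$\hat\phi(\xi)=\int_\xi^\infty E(\xi,\xi')\hat f(\xi')\,d\xi',\qquad E(\xi,\xi')=\exp\Big(iy_0(\xi'-\xi)-d^3\int_\xi^{\xi'}\kappa^2\Big). \tag{3.2}$$

Thus $|\hat\phi|\le\Phi$, where $-\Phi'+d^3\kappa^2\Phi=|\hat f|$. Multiply by a nondecreasing weight $\varpi$ and integrate. Using also $|E|\le e^{-d^3(\xi'-\xi)^3/12}$, we get

$$\sum_m\sup_\xi\varpi|\hat\phi_m|+|\varpi'\phi|+|(d+d^3\lambda^2)\varpi\phi|+|\varpi\,(y-y_0)\phi|\lesssim|\varpi T\phi|. \tag{3.3}$$

We have $|\sigma f|+|\operatorname{div}\mathbf F|\lesssim[\mathbf F]$. Apply (3.3) to $\Delta v$ with $\varpi=\sigma$. Where $\kappa\ge\frac12$ we have $\kappa\asymp\lambda$, and this gives all the bounds on $v$. For $|v|$ itself, use $\sigma'=\lambda^{-2}$ on $\xi<0$ and the supremum bound on $\xi>0$. In the same region, $|\lambda\nabla p|\lesssim|v|+|\operatorname{div}\mathbf F|$.

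The region $\kappa<\frac12$ occurs only for $m=0$. There

$$\kappa^2|\hat v(\xi)|\lesssim k^2|B|+\int_{|\xi'|\le|\xi|}|\hat f|,\qquad\int_{|\xi|\le1}\kappa^{-2}|\hat f|\lesssim[\mathbf F]_* .$$

Hence $\sup|\hat v|+\int|\hat v|/\kappa\lesssim|B|+[\mathbf F]_*$, which also bounds $\nabla p$.

Now apply (3.3) to $w$ with $\varpi=\rho$. The bounds on $u$ follow from $au=iv_y-bw$, and that on $(y-y_0)\mathbf u$ from (2.6). The second inequality follows from

$$-k^2B=\int_0^\infty E(0,\xi)\hat f_0(\xi)\,d\xi. \tag{3.4}$$
∎

### 3.2 Perturbation by a Streak

Let $|\chi|_*=|\lambda^{5/4}(1+\delta\lambda)^2\nabla\chi|$.

**Lemma 3.2.** *If $|\chi|_*$ is small and $\delta\le\eta$, then $\mathbf F_\chi$ is analytic in $\chi$ and $[\mathbf F_\chi]_*\lesssim|\chi|_*|||\mathbf u|||$. This estimate and Lemma 3.1 remain true when the norms $|\cdot|$ of forces and solutions carry the extra weight $(1+\xi_+)^{1/4}$.*

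*Proof.* A frequency shift $(m',\xi')$ changes $\rho$, $\rho/K$ and $\lambda$ by at most a factor $C(1+|m'|+|\xi'|)$. So $[\Gamma\mathbf u]\lesssim|\Gamma|_1[\mathbf u]$ for a scalar $\Gamma(y,z)$. For a matrix $\Gamma$ that does not couple the first component with the others,

$$[\Gamma\mathbf u]\lesssim|\Gamma|_1[\mathbf u]+|\Gamma|\,[\lambda\mathbf u]. \tag{3.5}$$

Now $\mathcal L-\Delta=\Gamma_0\nabla^2+\Gamma_1\nabla+\Gamma_2$. Here $\Gamma_0$ acts as a scalar, $\Gamma_1$ and $\Gamma_2$ are matrices of the above kind, and $|\Gamma_\iota|_\alpha\lesssim|\nabla\chi|_{\iota+\alpha}$. This bounds the viscous term in $[\cdot]$.

Moving one derivative outside the product shows that the part of its components $(aF_1,F_2,F_3)$ with $\lambda\le L$ has norm $\lesssim Ld\,|\chi|_*|||\mathbf u|||$. Since $\kappa\gtrsim\eta$, this gives the bound in $[\cdot]_*$. The pressure term is bounded by $|g-I|_1|\lambda\nabla p|$.

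The extra weight is nondecreasing, so (3.3) still applies. It costs a quarter of a derivative on the coefficients, which $|\chi|_*$ provides. ∎

From now on $|\chi|_*\lesssim\eta^{1/2}$. If $a\ge\eta^{1/8}$, a Neumann series solves (2.6).

Classes with $a<\eta^{1/8}$ are called *long*. For these we prescribe $B$, and add to the mode $m=0$ a force $\gamma a^{-1}\psi(y)\mathbf e_x$ with $\gamma$ unknown. We take $\hat\psi e^{i\xi y_0}$ to be a fixed nonnegative bump in $1<\xi<2$ with $\int\xi\hat\psi e^{i\xi y_0}d\xi=1$. By (3.4), $|\gamma|\lesssim k^2|B|+[\mathbf F]$ when $\chi=0$. A Neumann series therefore solves this *bordered* problem with uniform bounds.

Let $\mathbf u[\chi]$ and $\gamma[\chi]$ be its solution for $\mathbf F=0$ and $B=\sqrt{5/2}/\pi$. The unbordered problem is uniquely solvable exactly when $\gamma[\chi]\neq0$.

The weighted estimate controls large positive $\xi$, and the low-frequency estimate controls bounded $\xi$. So the viscous part $\mathbf F^{\rm visc}$ of $\mathbf F_\chi$ at $\mathbf u[\chi]$, and its derivative in $\chi$, satisfy

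$$[\mathbf 1_{\xi>-L}\mathbf F^{\rm visc}_m]\to0\quad\text{as }\delta\to0,\text{ for fixed }m\text{ and }L. \tag{3.6}$$

### 3.3 Long Waves

Let $X(y)$ be real with $|\hat X|\lesssim(1+|\xi|)^{-5}$, and let $X_\delta$ be its convolution with a Gaussian of width $\delta$. Write $\Delta_1=\partial_y^2-1$ and $\zeta=y-y_0-i0$. Define

$$Q=2\Delta_1^{-2}\big(\Delta_1X/\zeta\big),\qquad\Psi=\tfrac54(X'^2+X^2)+\tfrac12(XQ)',$$

$$D(y_0)=\frac12\int\frac{\Psi'}{\zeta}\,dy=i\pi\int_0^\infty\widehat{\Psi'}\,e^{i\xi y_0}\,d\xi .$$

The dispersion function $D$ is analytic for $\operatorname{Im}y_0>0$, continuous up to the real axis, and tends to $0$ at infinity.

The kernel of $\Delta_1^{-2}$ is $h/4$, where $h(s)=(1+|s|)e^{-|s|}$. Since $\Delta_1(e^{-|s|}\operatorname{sgn}s)$ is twice the derivative of the Dirac mass, for real $y_0$ we have

$$Z(y_0):=\operatorname{Re}Q(y_0)+X'(y_0)=\frac12\,\mathrm{p.v.}\!\int\Delta_1X(y_0+s)\,\frac{e^{-|s|}}{s}\,ds. \tag{3.7}$$

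**Lemma 3.3.** (a) *Fix $n$ and a real $y_0$. At $\chi=0$ the stress $\delta\,w\bar w/j$ of $\mathbf u[\chi]$ tends to a point mass at $y_0$, of size $I=2\pi n^{1/3}\int_0^\infty e^{-2\tau^3/3}d\tau$. Its derivative in the direction $X_\delta\cos(z-z_0)$ tends to this point mass multiplied by*
$$(2Z-X'/3)(y_0)\cos(z-z_0).$$
*Convergence means bounded pointwise convergence of Fourier transforms.*

(b) *Let $\varepsilon^2\asymp\eta$. Suppose that $\chi-\chi_0=\varepsilon X_\delta\cos z+o(\varepsilon)$ and $\chi_0=O(\varepsilon^2)$ in $|\cdot|_*$, and that $\chi_0'=\frac12\varepsilon^2(X'^2+X^2)+o(\varepsilon^2)$ in $|\cdot|_1$. Then, uniformly over long classes,*

$$\gamma[\chi]=\frac{\sqrt{2/3}\,a}{\pi}\big(\varepsilon^2D(y_0)-C_*a+o(a)\big),\qquad C_*=\tfrac32\big(\tfrac53\big)^{3/2}. \tag{3.8}$$

*Proof.* Superscripts $0$ and $1$ denote the value and the derivative at $\chi=0$.

*The unperturbed wave.* By (3.1) and (3.2), the transform of $\nabla p^0$ is $O(k^2\kappa^{-3})$. For $|\xi|\le1$, that of $-p_z^0$ is $\frac2\pi k^3\kappa^{-4}e^{-i\xi y_0}(1+o(1))$. These transforms concentrate at $\xi=0$. So on any fixed function with finite norm $|\cdot|_1$, multiplication by $\nabla p^0$ agrees up to $o(1)$ with multiplication by the bounded constant $\nabla p^0|_{y=0}$. For bounded $y_0$ this constant tends to $-(\sqrt{3/2},0,1)$.

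*The first-order wave.* Take $\chi=X_\delta e^{\pm iz}$ and $y_0$ bounded. The pressure part of the force tends to $(aF_1,F_2,F_3)=(0,-\chi_z,\chi_y)$, for which $f=-\Delta\chi_z$ and $\operatorname{div}\mathbf F=0$. By (3.6), the viscous part does not affect the limit of $\widehat{\Delta v}$ at any fixed $\xi$. Then (3.1) gives

$$\Delta v^1\to\mp e^{\pm iz}\Delta_1X/\zeta,\qquad-p_z^1\to Qe^{\pm iz}.$$

The pressure converges in the norm $|\rho\nabla p|$. On $\xi>-L$ this follows from dominated convergence and (3.6). The region $\xi<-L$ contributes $O(1/L)$, because $\rho/\kappa\lesssim1/L$ there.

*Part (a).* Translate $y_0$ to $0$ and put $\tau=-d\xi$. In the equation for $w^1$, the terms $-p_z^1+\chi_y$ converge in $|\cdot|$. They therefore become a point source at $\tau=0$ of strength $(Q+X')(y_0)$. The viscous term is $-2\chi_yd^3w^0_{yy}+o(1)$. By (3.2), the transforms converge boundedly and in $L^1(d\tau)$ to functions supported in $\tau>0$:

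$$\hat w^0\to e^{-\tau^3/3},\qquad\hat w^1\to\big(Q+X'+\tfrac23X'\tau^3\big)(y_0)\,e^{-\tau^3/3}.$$

The mean of $\tau^3$ with respect to $e^{-2\tau^3/3}d\tau$ is $\frac12$. So $\delta w\bar w$ has relative variation $2Z+\frac23X'$. The factor $1/j$ adds $-X'$.

*Part (b).* We use (3.4). The viscous term is negligible by (3.6), and $F_2$ contributes $O(k^2\varepsilon^2)$. The other components are $F_1=-\chi_yp_x$ and $F_3=\chi_zp_y-\chi_yp_z$. Insert $\nabla p=\nabla p^0-\varepsilon\nabla(Q\sin z)+o(\varepsilon)$. In the mode $m=0$, where $a^2/b^2=\frac32$, this gives

$$aF_1+bF_3=b\varepsilon^2(\Psi+o(1))\quad\text{in the norm }|\rho\,\cdot|.$$

Hence $-k^2B=\gamma(1+o(1))-b\varepsilon^2D/\pi+o(a^2)$, which is (3.8).

If instead $|y_0|\to\infty$, pass to a subsequence along which $\nabla p^0|_{y=0}$ converges. By the Riemann–Lebesgue lemma in (3.2), $\widehat{\Delta v^1}\to0$, and $\nabla p^1$ converges as before. The same lemma shows that the contribution of the streak to (3.4) is $o(a^2)$. This agrees with $D(\infty)=0$. ∎

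## 4. The Exceptional Classes

We now estimate the modes with $n=0$, show that $\mathcal N$ is a small perturbation, and compute the feedback of a streak on itself through the waves.

### 4.1 Estimates

For $n=0$ and $l\ne0$, equation (2.3) divided by $\eta$ reads
$$-ilc\,\mathbf u+\eta^{-1}v\mathbf e_x+g\nabla p-\delta^3\mathcal L\mathbf u=\mathbf F,\qquad \mathbf F=-\delta^3\mathcal N_{0,l}.$$
For these classes we define

$$[\mathbf F]=\|\lambda(\delta^{1/4}F_1,\delta^{-1/4}F_2,\delta^{-1/4}F_3)\|,\qquad|||\mathbf u|||=[(1+\delta^3\lambda^2)\mathbf u]+[\nabla p].$$

When $\chi=0$ the equation has constant coefficients, and $|||\mathbf u|||\lesssim[\mathbf F]$. The streak perturbs it by $O(|\chi|_*)$, as in Lemma 3.2.

The norm of a whole wave is $|||\mathbf u|||=\sum_{n\ge0,\,l}\max(n,1)\,|||\mathbf u_{n,l}|||$. Suppose that it is bounded. Using $d^{-3}=n\delta^{-3}$ and the Cauchy–Schwarz inequality, and summing over all classes, we find

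$$\begin{gathered}\delta^\alpha|v|_\alpha+\delta^{1+\alpha}|(u,w)|_\alpha\lesssim1\quad(\alpha=0,1,2),\\ \delta^{1+\alpha}|(au,Kw)|_\alpha\lesssim1\quad(\alpha=0,1),\qquad\|v\|+\delta^{1/2}\|(u,Kw)\|\lesssim1.\end{gathered} \tag{4.1}$$

Here the constants in the bounds on $u$, and only those, depend on $\eta$.

For the steady unknown $M=(\chi,V,W,\Pi)$ put $\mu=1+\delta^{9/4}\lambda^2$, $\|\phi\|_\alpha=\|\mu\lambda^\alpha\phi\|$, and

$$\|M\|=\|\nabla\chi\|_2+\|\nabla(V,W)\|_0+\|\Pi\|_0+\|W_0'\|_{L^1}.$$

We give $S$ the same norm as $W$. The Cauchy–Schwarz inequality gives

$$|\mu\phi|\lesssim\|\phi\|_1,\qquad|\phi|_\alpha\lesssim\delta^{-\frac98(\alpha+\frac12)}\|\phi\|_0\quad(0\le\alpha\le\tfrac54). \tag{4.2}$$

It also gives $|\chi|_*\lesssim\|M\|$. For a single mode $m\ne0$ this improves to

$$|\chi|_*\lesssim(|m|^{-1/4}+\delta^{1/32})\|M\|. \tag{4.3}$$

Let $\mathcal S\Sigma$ be the solution of (2.4) with a given $\Sigma$ and the other right sides set to zero.

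**Lemma 4.1.** *For small $\|M\|$ and bounded $|||\mathbf u|||$, equation (2.4) has the form*
$$M=\mathcal S(PR)+\mathcal Q(M).$$
*Both terms are analytic and uniformly bounded, and $\mathcal Q=O(\|M\|^2)$. The entries $R_{yy}$ and $R_{yz}$ contribute $O(\delta^{1/4})$. Equation (2.5) determines $S=O_\eta(1)$ analytically.*

*Proof.* Solving the constant-coefficient equations gives

$$\|\mathcal S\Sigma\|\lesssim\|\Sigma_{\cdot y}\|_0+\|\partial_z\Sigma_{\cdot z}\|_{-1}+\|\Sigma_{zy,0}\|_{L^1}.$$

The other two right sides of (2.4) are needed in $\|\cdot\|_0$ and $\|\cdot\|_1$ respectively.

The weight $\mu$ is submultiplicative up to a constant, so $\|\phi\phi'\|_\alpha\lesssim\|\phi\|_{\max(\alpha,1)}\|\phi'\|_\alpha$. The low-frequency part of $W_0$ is a smooth bounded multiplier. Each term of $\Sigma_{zy,0}$ is a product of two $L^2$ functions, because $V_0=0$. This gives the bound on $\mathcal Q$.

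By (4.1), $R_{yy}$ and $R_{yz}$ are $O(\delta^{1/2})$ in $L^1$ and in $\|\cdot\|$. With two derivatives they are $O(\delta^{-2})$ in $\|\cdot\|$. Hence they are $O(\delta^{1/4})$ in $\|\cdot\|_0$. Also

$$\sum_mK\sup_\xi|\hat R_{zz,m}|\lesssim1,\qquad\|K\lambda R_{zz}\|\lesssim\delta^{-3/2}.$$

The entry $R_{zz}$ occurs only in $\Sigma_{\cdot z}$, with coefficient $\Gamma=(\chi_z,1)/j$, and

$$\|\partial_z(\Gamma R_{zz})\|_{-1}\lesssim|\Gamma|_1+\delta^{3/4}|\Gamma|_2. \tag{4.4}$$

The last term, which comes from $\mu-1$, is $O(\delta^{3/16})$ by (4.2).

Finally, (2.5) is a small perturbation of Poisson's equation. Its flux $\delta^{3/2}\langle u\mathbf u\rangle$ is $O_\eta(1)$ in $\|\cdot\|_0$ and in $L^1$. ∎

**Lemma 4.2.** *Under the same assumptions, the force due to $\mathcal N$ is analytic and satisfies $\sum\max(n,1)[\mathbf F_{n,l}]\lesssim_\eta\delta^{1/4}$.*

*Proof.* *Products of waves.* By Leibniz's rule and (4.1),
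$$|\lambda(\mathbf u\cdot\nabla v)|+|\lambda(\mathbf u\cdot\nabla w)|\lesssim_\eta\delta^{-3}.$$
The first component is $\operatorname{div}(u\mathbf u)$. Its norm is bounded by
$$|a\lambda(u^2)|+|a\lambda(uw)|+|\lambda^2(uv)|\lesssim_\eta\delta^{-3}.$$
Terms in which the derivative falls on $P$ are bounded by $|\nabla\chi|_1\delta^{-3}+|\nabla\chi|_2\delta^{-2}$. Since $nd^3=\delta^3$, the contribution to the classes $n\ge1$ is $O_\eta(\delta^{1/2})$.

For $n=0$ use the bounds on $R$ from the last proof, which hold for every $l$, together with $\|\lambda^2(u\mathbf u)\|\lesssim_\eta\delta^{-7/2}$. The contribution is $O_\eta(\delta^{1/4})$.

*Products with steady fields.* First remove from $W_0$ and $S_0$ their low-frequency parts, using a smooth cutoff in $|\xi|\le1$. For $n\ge1$, by (3.5) and (4.2), the terms containing $\mathbf V$ have operator norm
$$\lesssim d\,\delta^{-9/16}+d^2\delta^{-27/16}\lesssim\delta^{5/16}.$$
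The field $\delta^{-1}S\mathbf e_x$ obeys the bounds in $|\cdot|_\alpha$ of (4.1), so the first step covers the terms containing $S$.

A removed part $\phi$ is bounded but need not decay. With $y_1=\operatorname{Re}y_0$, write

$$\phi(y)=\phi(y_1)+\int\frac{e^{i\xi(y-y_1)}-1}{i\xi}\,e^{i\xi y_1}\widehat{\phi'}(\xi)\,d\xi,$$

where $\widehat{\phi'}$ is bounded. Split the integral at $|\xi|=1/K$, and take a factor $y-y_1$ out of the inner part. This gives
$$[\phi K\mathbf u]\lesssim_\eta[(y-y_1)\mathbf u]+[K^{5/4}\mathbf u]\lesssim d^{-9/4}|||\mathbf u|||.$$
Undifferentiated, $\phi$ multiplies only horizontal derivatives of $\mathbf u$, with a coefficient at most $d^3\delta^{-1/2}$. It therefore contributes $O_\eta(\delta^{1/4})$.

For $n=0$ the norms are based on $L^2$, so smooth bounded multipliers are harmless. The operator norm there is $\lesssim_\eta\delta^{3/2-9/16}+\delta^{3-27/16}$. ∎

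### 4.2 The Feedback Operator

Fix an integer $n_0\ge2$. We call the classes $(n_0,0)$ and $(1,\pm1)$ *active*. Their critical layers are at $c_0=0$ and $c_{\pm1}=\pm c$.

Let $\mathbf u$ be the sum of the three waves $iA_\iota\mathbf u[\chi]$ and their conjugates, where $A_0>0$ and $A_1=A_{-1}>0$. This field is odd when $\chi$ is. Put $J_\iota=2IA_\iota^2$, with $I$ as in Lemma 3.3. Then $\mathcal S(PR)$ is a function of $M$, and at $M=0$ it is $O(\delta^{1/4})$. Let $\mathcal K$ be its derivative there. It preserves $|m|$.

Define the profiles

$$G(y)=y(1+|y|)e^{-|y|},\qquad N(y)=(1+|y|+y^2/3)e^{-|y|}.$$

They satisfy $\Delta_1G=-4ye^{-|y|}$ and $\Delta_1N=-\frac43h$. For $m\ge1$ let

$$\mathcal K_mX=\sum_{\iota=-1}^1\frac{J_\iota}{16m}\Big(-(2Z-X'/3)(mc_\iota)\,G(\cdot-mc_\iota)+3X(mc_\iota)\,N(\cdot-mc_\iota)\Big). \tag{4.5}$$

**Lemma 4.3.** *On the mode $m=0$ the norm of $\mathcal K$ is $o(1)$. On the modes $\pm m$, $m\ge1$, it is $O(m^{-1/4})+o(1)$, uniformly in $m$. For fixed $m$, up to $o(1)$ in norm, $\mathcal K$ maps into the span of the responses to Gaussian stresses $\Sigma_{\cdot z}$ of width $\delta$ at the three layers. On this span it acts on streaks $m^{-1}X(my)\cos m(z-z_0)$ as $\mathcal K_m+o(1)$.*

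*Proof.* The first two claims follow from Lemma 4.1, (4.3) and (4.4).

By (3.3), $|(y-c_\iota)w^0|\lesssim1$. So the transform of the stress of the $\iota$th wave is $e^{-i\xi c_\iota}$ times a bounded function with derivative $O(\delta)$. Replacing this function by a Gaussian with the same value at $\xi=0$ changes (4.4) by $o(1)$.

For the action on the span, eliminate the roll from the linear system:

$$\Delta^3\chi=\partial_y\partial_z^2\Sigma_{zz}-\partial_z^3\Sigma_{yz}.$$

Take $m=1$. A point mass $\cos z$ in $\Sigma_{zz}$ produces $\chi=-\frac1{16}G\cos z$. A point mass $-\sin z$ in $\Sigma_{yz}$ produces $\chi=\frac3{16}N\cos z$. The first stress is given by Lemma 3.3(a), and the second is $\chi_zR_{zz}$. This gives (4.5). The calculation for general $m$ is the same after scaling $(y,z)$ by $m$. ∎

## 5. The Reduced Problem

A solution requires a streak that reproduces itself under (4.5), and for which (3.8) vanishes in the active classes. We solve these conditions for large $c$, where the outer layers lie in the tail of the streak made by the central one.

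### 5.1 The Dispersion Function

For odd $X$ we have $D(-\bar y_0)=\overline{D(y_0)}$.

**Lemma 5.1.** *For real $y_0$,*
$$\operatorname{Im}D=\frac\pi2\Big(\frac32X'(X''+X)+Z\,\Delta_1X\Big)(y_0). \tag{5.1}$$

*Proof.* Let $s=y-y_0$ and $Q_r=\operatorname{Re}Q$. We have $h'=-se^{-|s|}$ and $\Delta_1h=-2e^{-|s|}$. Differentiating the convolution that defines $Q$ gives, at $y_0$,
$$Q_r'=-X,\qquad Q_r''=-Q_r-2X',\qquad(XQ_r)''=Q_r\Delta_1X-4XX'.$$

Also $\operatorname{Im}Q=\frac\pi2\Delta_1X(y_0)\,h(s)$. From $\Delta_1(h/s)=2h/s^3$, in the sense of finite parts, we get $\mathrm{p.v.}\int(Xh)''/s\,dy=2Q_r(y_0)$.

So the term $\frac12(XQ)'$ of $\Psi$ contributes $\frac\pi2(Q_r\Delta_1X-2XX')$ to $\operatorname{Im}D$. The other term contributes $\frac{5\pi}4X'(X''+X)$. Their sum is (5.1). ∎

**Lemma 5.2.** *Let $D^0$ be the dispersion function of $X=-G$. Then $D^0(0)=15/8$, and $D^0(y_0)\sim C_0y_0^{-2}$ at infinity with $C_0>0$. There is a $y_*>0$ with $D^0(y_*)\le0$ such that*
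$$|\operatorname{Im}D^0(y)|\gtrsim\min(y,\,|y-y_*|,\,e^{-2y})\qquad(y>0).$$

*Proof.* For $y_0=0$ we have $Q=3N$. Then $\Psi'=(y+6y^2+10y^3-7y^4)e^{-2y}$ for $y>0$, and $D^0(0)=\int_0^\infty\Psi'/y\,dy=15/8$. Integration by parts gives the behaviour at infinity, with $C_0=\frac58\int(G'^2+G^2)$.

For $y\ge0$, formula (3.7) gives

$$Z(y)=2e^{-y}\big(1+y-y\Lambda(y)\big),\qquad\Lambda(y)=\int_0^\infty\big(e^{-2(s-y)_+}-e^{-2s}\big)\frac{ds}s. \tag{5.2}$$

The function $\Lambda$ is increasing and grows logarithmically. By (5.1),

$$\operatorname{Im}D^0(y)=\frac\pi2y^2e^{-2y}\Big(\frac5y+8+6y-3y^2-8\Lambda(y)\Big).$$

The bracket has negative derivative, because $6y^2(1-y)<5$. It therefore has exactly one zero $y_*$, which is simple. This gives the lower bound.

Suppose that $D^0(y_*)>0$. Then the curve $D^0(\mathbb R)$ misses the negative real axis. By the argument principle, so does the image of the upper half-plane. But $D^0(is)\sim-C_0/s^2$ is negative for large $s$. ∎

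### 5.2 Three Critical Layers

**Proposition 5.3.** *Let $c$ be large and $(J_0,J_1)$ near $(48/13,6)$.*

(a) *The operator $I-\mathcal K_m$ is invertible for $m\ge2$, and on even functions for $m=1$. There are a unique odd $X$ and a unique $\beta$ with $X-\mathcal K_1X=-\beta G$ and $X'(0)=-1$.*

(b) *Let $D$ be the dispersion function of this $X$. For every large $n_0$, the system*

$$\beta=0,\qquad\operatorname{Im}D(c)=0,\qquad rD(0)=C_*n_0,\qquad r\operatorname{Re}D(c)=C_* \tag{5.3}$$

*has a solution $(J_0,J_1,c,r)$ with $r>0$ and invertible Jacobian.*

(c) *At this solution, $|1-D(lc/n)/(nD(c))|$ is bounded below over all inactive classes with $n\ge1$.*

*Proof.* In this proof, error terms refer to $c\to\infty$.

(a) For $X=-G$ we have $(2Z-X'/3)(0)=13/3$. So on its range $\mathcal K_m$ is diagonal up to $O(e^{-mc/2})$, with entries $13J_\iota/(48m)$ and $3J_\iota/(16m)$. These are close to

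$$\frac1m,\qquad\frac9{13m},\qquad\frac{13}{8m},\qquad\frac9{8m}.$$

Only the first, for $m=1$, is close to $1$. It belongs to $G$, and the bordering removes it.

(b) Put $X_c=-G(c)\sim-c^2e^{-c}$. Then $X$ is the sum of $-(1+O(e^{-1.9c}))G$, of $X_c(g_1G+g_2N)(\cdot-c)$, and of the odd image of the latter. By (5.2), the central term contributes $o(X_c)$ to $Z(c)$ and to $\Delta_1X(c)$. So at $y=c$, in units of $X_c$ and up to $o(1)$,

$$X=1+g_2,\qquad X'=g_1-1,\qquad Z=-2g_1,\qquad\Delta_1X=-\tfrac43g_2 .$$

Equation (4.5) now gives

$$g_1=\frac{J_1}{13J_1-48}+o(1),\qquad g_2=\frac{3J_1}{16-3J_1}+o(1),\qquad\beta=1-\frac{13J_0}{48}+o(1).$$

By (5.1),

$$\operatorname{Im}D(c)=8\pi X_c^2\left(\frac{(J_1-6)(5J_1-24)}{(13J_1-48)(16-3J_1)}+o(1)\right).$$

The errors are rational functions of $J_0$ and $J_1$, whose coefficients are values of the explicit profiles and of (3.7) at $c$ and $2c$. They may be differentiated. So the first two equations of (5.3) determine $J_0(c)\to48/13$ and $J_1(c)\to6$ nondegenerately.

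The function $Q$ generated by a profile centred at $c_\iota$ is $O(e^{-0.97|y-c_\iota|})$ in local $C^{2,1/2}$ norms, uniformly in $y_0$. Hence $\Psi'$ differs from its value for $X=-G$ by $O(e^{-1.9c})$ in $C^{1/2}\cap L^1$. It follows that

$$D=D^0+O(e^{-1.9c})\quad\text{uniformly on }\mathbb R. \tag{5.4}$$

Thus $D(0)/D(c)\sim15c^2/(8C_0)$. This ratio is real-analytic in $c$, and the same estimates show that its derivative is asymptotic to $15c/(4C_0)$. It therefore takes each large integer value $n_0$ transversally. The last equation then determines $r>0$.

(c) Since $D$ is bounded and tends to zero at infinity, it suffices to exclude $D(y)=nD(c)$ with $y=lc/n\ge0$. If $l=0$, this forces $n=n_0$.

Let $l\ge1$. Then $n\lesssim c^2$, so $y\gtrsim1/c$. If $y\ge3c/4$, then $n=D(y)/D(c)\le16/9+o(1)$. So $n=1$, and then $l=1$.

If $y\le3c/4$, then (5.4) and Lemma 5.2 show that $y$ is exponentially close to $y_*$. But then $\operatorname{Re}D(y)$ is negative or exponentially small, whereas $D(c)\sim C_0/c^2$. ∎

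We fix such an $n_0$ and the corresponding solution of (5.3).

## 6. Periodic Solutions in Unbounded Shear

We now turn the solution of the reduced problem into an exact solution. We then show that it is localised, nondegenerate and unstable.

### 6.1 Existence

The speed $c$ is one of the unknowns, and changing it moves the critical layers. To avoid a loss of derivatives we substitute $y=sy'$, and scale $\chi,v,V,p$ by $s$. After division by powers of $s$, the problem with speed $sc$ becomes the problem with speed $c$, except that some terms acquire constant factors $s^\alpha$.

The terms $i(y-y_0)\mathbf u$ and $a^{-1}v\mathbf e_x$ and the divergence constraint acquire no factor. The other changes are perturbations of size $O(|s-1|)$ of the kinds estimated in Lemmas 3.2 and 4.1. So the equations are analytic in $s$ on a fixed neighbourhood of $1$, with uniform bounds. Dependence on $c$ is always understood in this way.

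**Theorem 6.1 (Unbounded Shear).** *For small $\eta$, and then for all small $\delta$, equations (2.3)–(2.5) have a real odd solution with $\chi=\varepsilon X_\delta\cos z+o(\varepsilon)$, $\varepsilon^2\asymp\eta$, and nonzero active waves. Fix the time origin by requiring $\hat v_0(0)$ to be imaginary in the class $(1,1)$. Then the linearisation in $(c,M,S,\mathbf u)$ is invertible.*

*Proof.* *Step 1.* Drop $\mathcal N$ and keep only the active classes. Take $(J_0,J_1,c,r)$ near the solution of (5.3), and let $\varepsilon=\sqrt{r\eta}$. Use the bordered waves of Section 4.2.

Let $M^*$ be the response to a Gaussian stress whose streak is $-G_\delta\cos z$. We solve

$$M=\mathcal S(PR)+\mathcal Q(M)+\varepsilon\beta M^*$$

for $(M,\beta)$, under the condition that the coefficient of $\cos z$ in $\chi_y(0,z)$ is $-\varepsilon$. By Lemma 4.3 and Proposition 5.3(a), the linear part has a uniformly bounded inverse. The contraction principle gives a solution with $\|M\|\lesssim\varepsilon$ and $\chi=\varepsilon X_\delta\cos z+o(\varepsilon)$. Moreover $\beta$ tends to its value in Proposition 5.3.

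The equation for $\chi_0'$ gives the remaining hypotheses of Lemma 3.3(b). By oddness, $\gamma$ is real in the class $(n_0,0)$, and takes conjugate values in the classes $(1,\pm1)$. So four real equations remain: $\beta=0$, and $\gamma/\eta^2=0$ in the active classes. Up to constant factors, their left sides converge to those of (5.3).

These left sides extend holomorphically to a fixed complex neighbourhood of the parameters, once each conjugate wave is replaced by the reflection of the wave with the opposite speed. They are uniformly bounded there. For $\gamma/\eta^2$ this follows from (3.4) and (3.6), since the pressure force in the mode $m=0$ has $F_1,F_3=O(\varepsilon^2)$ and $F_2=O(1)$.

By Vitali's theorem the convergence holds in $C^1$. So the four equations have a nondegenerate zero. This gives a solution of the truncated system. Its linearisation has an inverse of norm $O_\eta(1)$, because the bordered operators and the $4\times4$ Jacobian do.

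*Step 2.* Now include the inactive classes, still without $\mathcal N$, and set their waves equal to zero. They enter $R$ quadratically, so the linearisation is block diagonal.

The new blocks have inverses of norm $O_\eta(1)$. For $n=0$ this is shown in Section 4.1, and for $a\ge\eta^{1/8}$ in Section 3.2. For the long classes, (3.8) and Proposition 5.3(c) give $|\gamma[\chi]|\gtrsim a^2$.

The equations are analytic on a ball whose radius is independent of $\delta$, with bounds independent of $\delta$. By Lemmas 4.1 and 4.2, restoring $S$ and $\mathcal N$ is an analytic perturbation of size $O_\eta(\delta^{1/4})$. The implicit function theorem completes the proof. ∎

### 6.2 Localisation and Nondegeneracy

We return to physical coordinates. Call the viscosity of this solution $\nu_*$ and its frequency $\omega_*=\eta c$. For a solution of frequency $\omega$, put $\tau=\omega t$.

Let $\mathcal H$ be the space of divergence-free fields $\phi=\sum\phi_le^{-il\tau}$ with $\sum\|\phi_l\|_{H^1}<\infty$, whose average over $(x,z,\tau)$ vanishes. Norms are taken per unit horizontal area. An overbar now denotes this average, and $\phi_h$ is the horizontal part of $\phi$. By the flux conditions of Section 2.2, the solution is

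$$y\mathbf e_x+\mathbf m[\phi_*]+\phi_*,\qquad\mathbf m[\phi]=\nu_*^{-1}\int_0^y\overline{\phi_2\phi_h},\qquad\phi_*\in\mathcal H.$$

It satisfies $\mathcal G(\phi_*,\omega_*)=0$, where, modulo gradients and averages,

$$\mathcal G(\phi,\omega)=\omega\phi_\tau-\nu_*\Delta\phi+\mathbf W\cdot\nabla\phi+\phi_2\mathbf W'+\phi\cdot\nabla\phi,\qquad\mathbf W=y\mathbf e_x+\mathbf m[\phi]. \tag{6.1}$$

Let $\varrho_L(y)$ be a smooth even cutoff at scale $L$, and put $\mathbf m^L=(1-\varrho_L)\mathbf m$.

**Lemma 6.2.** *The field $\phi_*$ is smooth, and it decays exponentially in $y$ with all its derivatives. If $\phi\in\mathcal H$ is odd and $D_\phi\mathcal G\,\phi=\vartheta\,\partial_\tau\phi_*$, then $\vartheta=0$ and $\phi$ is a multiple of $\partial_\tau\phi_*$.*

*Proof.* The field $\phi_*$ is bounded, so Lemma A.1(a) with $\mathbf W=y\mathbf e_x$ gives spatial smoothness by iteration.

Next apply that lemma with $\mathbf W=y\mathbf e_x+\mathbf m^L$ and $L$ large. Use bounded weights that increase to $e^{\epsilon|y|}$. The remaining terms have compact support or small coefficients, so $\phi_*$ decays exponentially. The equation then controls time derivatives. The same argument applies to solutions in $\mathcal H$ of the linearised equation.

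Now $\phi$ defines an infinitesimal deformation $\dot{\mathbf q}$ of the solution, with $\dot\omega=-\vartheta$. The streak coordinate $Y=y\circ\Theta^{-1}$ solves $\nu_*\Delta Y=\langle\mathbf q\rangle\cdot\nabla Y$ with prescribed mean flux. The cross-stream part of $\langle\mathbf q\rangle/\nu_*$ is small in $L^\infty$. So the linearisation of this equation is a small perturbation of Poisson's equation. It has a unique odd solution $\dot Y$ with zero mean flux. Both $\nabla(Y-y)$ and $\nabla\dot Y$ are smooth and decay exponentially.

Put $\dot\chi=-j\,\dot Y\circ\Theta$ and $\dot s=\dot\omega/\omega_*$. Define the other variations by differentiating (2.2) and the substitution $y=sy'$. They have finite norms, by smoothness and decay, and they solve the linearised system of Theorem 6.1. After subtracting a multiple of $\partial_\tau\phi_*$ they also satisfy its phase condition. Hence they vanish. ∎

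### 6.3 Subharmonic Instability

Consider solutions $e^{\eta\theta t}\phi$ of the equations linearised at this solution, where $\phi$ is periodic in $\tau$ and consists of classes with $n\in\mathbb Z+\frac12$. Call $\theta$ an *exponent* if there is a nonzero such $\phi$ with $\sum\|\phi_l\|_{H^1}<\infty$.

**Lemma 6.3.** *For small $\eta$, and then for small $\delta$, there is a circle in $\operatorname{Re}\theta>0$ that encloses an exponent and passes through none.*

*Proof.* As in Lemma 6.2, eigenfunctions are smooth and decay exponentially. So we may work in the fixed coordinates $\Theta$, with the norms of Section 3. No exceptional class occurs, and the reflection $\mathbf x\mapsto-\mathbf x$ reduces $n<0$ to $n>0$. By the bilinear estimates of Lemma 4.2, the operator is (2.6) with $y_0=(lc+i\theta)/n$, up to $O_\eta(\delta^{1/4})$.

By (3.8), the multipliers $\gamma$ are proportional to

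$$\frac{D\big((lc+i\theta)/n\big)}{nD(c)}-1+o(1).$$

On the imaginary axis $D$ is real, and it runs from $n_0D(c)$ to $0$. So for $l=0$ and $n=n_0-\frac12$, the limit function has a zero $\theta_0>0$.

Only finitely many of the limit functions are small near $\theta_0$. Choose a small circle around $\theta_0$ that avoids their zeros, and border these classes. The problem reduces to a finite matrix, analytic in $\theta$, which equals $\operatorname{diag}(\gamma)+O_\eta(\delta^{1/4})$. Rouché's theorem applied to its determinant proves the claim. ∎

## 7. Couette and Kolmogorov Flows

From now on $\eta$ and $\delta$ are fixed. We place a small copy of the solution of Section 6 at $y=0$, and correct it to an exact solution of (2.1).

### 7.1 Periodic Orbits

**Theorem 7.1 (Periodic Orbits).** *In each of the settings (T) and (C) there is a constant $C$ with the following property. For $0<\nu<1/C$, equation (2.1) has at least $\nu^{-3/2}/C$ smooth time-periodic solutions, no two of which are translates of each other. None is steady in any uniformly moving frame. Each has a period in $[1/C,C]$, and*
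$$\sup_t\|\mathbf q-U\mathbf e_x\|_{H^1}\le C\nu^{1/4}.$$

*Proof.* Magnify lengths and velocities by $H=(\nu_*/\nu)^{1/2}$. The viscosity becomes $\nu_*$, and the profile becomes $U_H=HU(y/H)$. Then $U_H\to y$ locally, $U_H'$ is bounded, and $U_H''=O(1/H)$.

In (T), the periods lying in the plane $y=0$ form a lattice of rank two, because $U$ is not constant. So in both settings the horizontal wavevectors form a lattice of mesh $O(1/H)$. Choose in it $\mathbf k_1$ near $(\eta,\sqrt{2/3}\,\eta)$ and $\mathbf k_2$ near $(0,1)$. In (C), take $\mathbf k_2$ parallel to the $z$-axis.

We seek odd solutions whose horizontal wavevectors lie in $\mathbb Z\mathbf k_1+\mathbb Z\mathbf k_2$, and identify fields on different lattices through their Fourier coefficients. Define $\mathcal H$ and $\mathcal G$ as before, with $U_H$ in place of $y$ and with the boundary conditions of the domain. In the definition of $\mathbf m$, subtract from the integrand its average over $y$. Zeros of $\mathcal G$ then solve (2.1). The nonlinear terms are bounded multilinear maps from $\mathcal H$ to $\ell^1H^{-1}$, uniformly in $H$.

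Let $\mathcal P\phi=\phi-\nabla_h\Delta_h^{-1}\operatorname{div}\phi$, and put $\phi^0=\mathcal P(\varrho_{H^{1/2}}\phi_*)$. By Lemma 6.2, $\mathcal G(\phi^0,\omega_*)\to0$ as $H\to\infty$ and $\mathbf k_1,\mathbf k_2$ approach their limiting values. For $\omega$ near $\omega_*$, consider the problem

$$\mathcal G(\phi,\omega)=\vartheta\phi^0_\tau,\qquad\phi-\phi^0\perp\phi^0_\tau, \tag{7.1}$$

for the unknowns $(\phi,\vartheta)$.

*The linearisation of (7.1) at $\phi^0$ has a uniformly bounded inverse.* For fixed $H$ it is Fredholm of index zero, so an a priori estimate suffices. If the estimate fails, there are parameters approaching their limits, and pairs $(\phi^{(\iota)},\vartheta^{(\iota)})$ of norm one, whose images tend to zero. Any local weak limit solves the linearised problem on the line, so it vanishes by Lemma 6.2.

To control high temporal frequencies, test the $l$th equation with $\mathcal P(\varrho_L^2\phi^{(\iota)}_l)$ and take the imaginary part. The correction made by $\mathcal P$ is $O(1/L)$. This gives

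$$\sum_{|l|\ge l_0}\|\varrho_L\phi^{(\iota)}_l\|_{L^2}\lesssim L^{-1/2}+C_L\,l_0^{-1/2}.$$

Together with Rellich's theorem, this shows that $\phi^{(\iota)}\to0$ in $\ell^1L^2_{\rm loc}$. So all terms with a decaying coefficient tend to zero in $\ell^1H^{-1}$, including those from the variation of $\mathbf m$.

What remains is the operator of Lemma A.1, with $\mathbf W=U_H\mathbf e_x+\mathbf m^L$ and $L$ large but fixed. That lemma gives $\phi^{(\iota)}\to0$ in $\mathcal H$, a contradiction.

*Solving for the frequency.* The pair $(\phi^0,\omega-\omega_*)$ solves (7.1) up to the small error $\mathcal G(\phi^0,\omega_*)$. The contraction principle gives an exact solution close to it, for all $\omega$ in a fixed interval around $\omega_*$. For fixed $H$ this solution is continuous in $\omega$. Since $\vartheta-(\omega-\omega_*)$ is uniformly small, $\vartheta$ vanishes for some $\omega$. This gives a periodic solution, which is smooth by parabolic regularity. Undoing the magnification gives the $H^1$ bound.

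*Distinguishing the solutions.* By Theorem 6.1, the solution has a nonzero coefficient at $\mathbf k_2$. It also has a nonzero coefficient at some $\mathbf k_1+m\mathbf k_2$ with frequency $\omega$. By oddness and reality, the latter wavevector occurs with frequency $-\omega$ as well. A travelling wave has only one frequency for each wavevector, so our solution is not one.

The horizontal spectrum generates exactly $\mathbb Z\mathbf k_1+\mathbb Z\mathbf k_2$, and distinct nearby bases generate distinct lattices. There are at least $H^3/C$ admissible bases. ∎

### 7.2 Degrees of Freedom

The weak global attractor [10] consists of the values of Leray–Hopf solutions that are defined and bounded in $L^2$ for all $t\in\mathbb R$. In (T) we take the total momentum to be zero.

**Theorem 7.2 (Degrees of Freedom).** *The constant $C$ can be chosen so that each orbit of Theorem 7.1 has at least $1/(C\nu)$ Floquet multipliers of modulus at least $1+1/C$. The weak global attractor therefore contains a manifold of smooth velocity fields of dimension at least $1/(C\nu)$.*

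*Proof.* In the magnified domain, let $\mathbf k$ be an admissible horizontal wavevector near $\mathbf k_1/2$. The linearised equations preserve the fields whose horizontal spectrum lies in $\mathbf k+\mathbb Z\mathbf k_1+\mathbb Z\mathbf k_2$. These wavevectors stay away from zero. In (C), so do their streamwise components.

Let $\mathcal A(\theta)$ be the linearised operator on such time-periodic fields, with $\eta\theta$ added. On the circle of Lemma 6.3 the limit problem has no kernel. So the compactness argument of the previous proof bounds $\mathcal A(\theta)^{-1}$ uniformly on that circle.

If $\mathcal A$ were invertible throughout the disc, the maximum principle would give the same bound inside. But cutting off the eigenfunction of Lemma 6.3 gives a field of norm one whose image, at the enclosed exponent, tends to zero.

So the disc contains an exponent whenever $H$ is large and $\mathbf k,\mathbf k_1,\mathbf k_2$ lie in fixed small neighbourhoods of their limits. There are at least $H^2/C$ such $\mathbf k$. The corresponding Floquet solutions have disjoint spectra, so they are independent.

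The period map is smooth near the orbit and has compact derivative. Its local unstable manifold has dimension equal to the number of multipliers outside the unit circle [12]. Solutions on this manifold converge to the orbit as $t\to-\infty$. They continue forward as bounded Leray–Hopf solutions, so they lie in the attractor. ∎

## 8. Conclusion

In the linearised inviscid problem, the exceptional classes of [8] produce only algebraic growth. We have shown that with viscosity and nonlinearity they close a feedback loop. A roll creates a streak, the streak makes three long waves neutral, and the stresses in their critical layers drive the roll. The loop needs only a local shear, so it operates in every box and for every direction of the flow. Linear stability at all Reynolds numbers is therefore compatible with permanent unsteady motion, and with an unbounded number of degrees of freedom.

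The orbits found here are unstable and live on the scale $\mathrm{Re}^{-1/2}$. The Reynolds number at which they appear is not estimated. The dimension bound concerns the global attractor, and says nothing about minimal attracting sets. Whether these flows have chaotic invariant sets is not decided by our results.

## Appendix A. The Resolvent of a Nearly Linear Shear

Fix $\nu_*,k_0,a_0>0$. Let $\mathbf W(y)$ be horizontal with bounded derivative, let $\mathbf k=(a,b)$ satisfy $k=|\mathbf k|\ge k_0$, and let $\operatorname{Re}\theta$ be nonnegative and bounded. Consider

$$A\phi+\phi_2\mathbf W'+\nabla p=\mathbf F,\qquad\operatorname{div}\phi=0,\qquad A=\theta+i\mathbf k\cdot\mathbf W-\nu_*\Delta .$$

**Lemma A.1.** *In the following cases $\|\phi\|_{H^1}\le C\|\mathbf F\|_{H^{-1}}$, uniformly in $\mathbf k$, $\theta$ and the size of the domain.*

(a) *The domain is the line, or an interval with ends identified up to a phase, and $\|\mathbf W''\|_\infty$ is small. On the line the estimate also holds with slowly varying weights. It holds from $H^{\alpha-1}$ to $H^{\alpha+1}$ if the higher derivatives of $\mathbf W$ are bounded.*

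(b) *The domain is a long interval with no-slip ends, $\|\mathbf W'-\mathbf e_x\|_\infty$ is small, and either $a=0$ or $|a|\ge a_0$.*

For $\mathbf k=0$ and $|\theta|$ bounded below we have $\phi_2=0$ in our applications, and the same estimates hold for the heat operator.

*Proof.* (a) By coercivity, $A^{-1}$ maps $H^{-1}$ to $H^1$. Since $[\partial_y,A]=i\mathbf k\cdot\mathbf W'$, it maps $L^2$ to $H^2$, and by duality $H^{-2}$ to $L^2$. The component $v=\phi_2$ satisfies

$$A\Delta v=i\mathbf k\cdot\mathbf W''v-k^2F_2-i\mathbf k\cdot\partial_y\mathbf F_h .$$

So $\|\Delta v\|_{L^2}\le Ck\|\mathbf F\|_{H^{-1}}$, after absorbing the small term. Incompressibility then bounds the component along $\mathbf k$. The remaining component solves $A\phi^\perp=F^\perp-v\mathbf W'^\perp$. Conjugation by a slowly varying weight adds small terms of lower order. Further commutation with $\partial_y$ gives the higher estimates.

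(b) For large $k$, test the equation with $\phi$. For $a=0$, test with $(0,\phi_2,\phi_3)$ and then with $(\phi_1,0,0)$.

Otherwise $\mathbf k$ lies in a compact set, and we argue by contradiction. Take a sequence with $\|\phi\|_{H^1}=1$, $\mathbf F\to0$, $\mathbf W'\to\mathbf e_x$ and lengths tending to infinity. The energy identity bounds $\|\phi\|_{L^2}$ below.

Let $y_1$ be the zero of $\operatorname{Im}\theta+\mathbf k\cdot\mathbf W$, with $\mathbf W$ extended linearly beyond the walls. Test with $\mathcal P(\varsigma(y-y_1)\phi)$, where $\varsigma$ is a smoothed sign function. This bounds $\int|y-y_1||\phi|^2$. After translation, a subsequence therefore converges to a nonzero $H^1$ solution of the homogeneous Couette problem, on a line or a half-line.

On the line, (3.2) gives $\Delta v=0$. On the half-line, after reflection, conjugation and scaling, $\Delta v$ is a multiple of $A_0'(z_0+y)$ on $y>0$, where

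$$A_0(z)=\int_{e^{i\pi/6}z}^\infty\operatorname{Ai}(s)\,ds,\qquad\operatorname{Im}z_0\le0 .$$

The no-slip condition requires $\int_0^\infty e^{-ky}\Delta v\,dy=0$. It is known that $A_0\ne0$ and $\operatorname{Re}(A_0'/A_0)<0$ in $\operatorname{Im}z\le0$; see [19] and [6, Section 8]. So $|A_0(z_0+y)|<|A_0(z_0)|$ for $y>0$, and

$$\int_0^\infty e^{-ky}A_0'(z_0+y)\,dy=-A_0(z_0)+k\int_0^\infty e^{-ky}A_0(z_0+y)\,dy\ne0 .$$

Hence $v=0$ in both cases. The energy identity then gives $\phi=0$, a contradiction. ∎
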